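\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=15cm,textheight=22cm,centering]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Linear flows on nilpotent covers of the torus]
{Ergodicity or escape for linear flows\\ on nilpotent covers of the torus}
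\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the recurrence problem, in almost every direction, for the linear flow on all branched covers of the flat torus with nilpotent deck group. Either the flow is ergodic in almost every direction, or in almost every direction all orbits escape at the exact rate $t^{1/\kappa}$ for some integer $\kappa$. The first case occurs precisely when a Riemann--Hilbert problem is solvable for every flat complex structure on the torus. Absence of drift, which decides recurrence for abelian covers of the torus, is no longer sufficient.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact translation surface, $\Sigma\subset M$ a finite set, and $\rho$ a homomorphism of $\pi_1(M\setminus\Sigma)$ onto a group $G$. The kernel of $\rho$ defines a regular cover with deck group $G$, which carries an area preserving linear flow in each direction. If $G$ is finite, this flow is ergodic in almost every direction, by Kerckhoff--Masur--Smillie \cite{KMS}. If $G$ is infinite, so is the area, and one is led to the

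\medskip
\noindent{\bf Recurrence problem}: {\it For which $\rho$ is the linear flow recurrent in almost every direction, and when is it then ergodic?}
\medskip

\noindent
Here recurrent means conservative with respect to area. We refer to \cite{DHV} for background on such surfaces.

Most of what is known concerns abelian groups. Hooper and Weiss \cite{HoW} showed that a $\Z$-cover is recurrent exactly when it has no drift, that is, when the mean velocity of the orbits in the deck group is zero. Avila and Hubert \cite{AH} proved recurrence for the wind-tree model, where $G=\Z^2$. Ergodic families were found by Hubert--Weiss \cite{HuW}, Ralston--Troubetzkoy \cite{RT} and Fr\k{a}czek--Schmoll \cite{FS}; see also the recent preprint \cite{Ab}. On the other hand, Fr\k{a}czek and Ulcigrai \cite{FU} showed that recurrent covers of surfaces of higher genus often fail to be ergodic.

When $M$ is the torus, the problem contains the classical one for the skew products
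\begin{equation}\label{T}
T_{\alpha,\varphi}:\T\times G\to\T\times G,\qquad (x,g)\mapsto (x+\alpha,\,g\varphi(x)),
\end{equation}
where $\T=\R/\Z$ and $\varphi$ is a step function. For $G=\Z^d$ and irrational $\alpha$, the Denjoy--Koksma inequality shows that every $\varphi$ of mean zero is recurrent. Ergodicity was studied by Conze--Keane \cite{CK}, Oren \cite{Or}, Conze--Pi\k{e}kniewska \cite{CP} and Aaronson--Bromberg--Chandgotia \cite{ABC}, among others.

Much less is known for nilpotent groups. Greschonig \cite{Gr} gave a sufficient condition for the recurrence of unipotent cocycles and constructed an ergodic extension of a rotation by the discrete Heisenberg group. Continuous cocycles were treated from the topological point of view in \cite{GH}. The work closest to ours is that of Hooper \cite{Ho}, who classified the invariant measures on surfaces which come from Thurston's construction and have a cocompact nilpotent symmetry group. His results hold in the renormalizable directions, which, outside one extremal case, form a set of measure zero. We know of no earlier criterion for almost every direction, even for Heisenberg covers of the torus.

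The new difficulty appears in the product $\varphi_n(x)=\varphi(x)\varphi(x+\alpha)\cdots\varphi(x+(n-1)\alpha)$. In a group of class two, with $f=\log\varphi$,
\begin{equation}\label{double}
\log\varphi_n(x)=\sum_{0\le r<n}f(x+r\alpha)+\frac12\sum_{0\le r<s<n}[f(x+r\alpha),f(x+s\alpha)].
\end{equation}
The double sum may grow linearly although $f$ has mean zero. Its rate of growth is a series with small divisors, which depends on $\alpha$ in an irregular way. In groups of higher class, each further term of the lower central series may produce a drift of its own.

In this paper we solve the recurrence problem for {\it all nilpotent covers of the torus}. Let $\Sigma=\{p_1,\dots,p_m\}\subset\T^2$ with $m\ge1$, put $X=\T^2\setminus\Sigma$, and fix $p_0\in X$. Let $\rho$ be a homomorphism of $\Pi=\pi_1(X,p_0)$ onto a nilpotent group $G$, and let $X_\rho$ be the associated cover. We denote by $S_t$ the flow with velocity $(\alpha,-1)$ on $X$ and on its covers. For $p\in X$ choose, measurably, a path $\sigma_p$ in $X$ from $p_0$ to $p$ which consists of two segments of length at most $1$. If the orbit segment $\gamma$ from $p$ to $q=S_tp$ avoids $\Sigma$, its {\it displacement} is
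\[
g_t(p)=\rho(\sigma_p\,\gamma\,\sigma_q^{-1})\in G .
\]
We measure it by a word length $|\cdot|$ on $G$. The cover has {\it no drift} if $\chi(g_t(p))=o(t)$ for almost every $\alpha$ and $p$, for every homomorphism $\chi:G\to\R$.

Let $\fn$ be the complexified Lie algebra of the Malcev completion of $G$, and let $\fn=\fn_1\supset\fn_2\supset\cdots$ be its lower central series. We also regard $\rho$ as a homomorphism into $\exp\fn$. For $\tau$ in the upper half-plane $\HH$, the coordinate $z=x+\tau y$ turns $\T^2$ into the elliptic curve $E_\tau=\C/(\Z+\tau\Z)$. A {\it Fuchsian form} on $E_\tau$ is a vector valued meromorphic $1$-form whose poles are simple and lie in $\Sigma$. We call $\rho$ {\it Fuchsian} if, for every $\tau\in\HH$, it is the monodromy of the system $d\Psi=\Psi\Omega$ for some $\fn$-valued Fuchsian form $\Omega$ on $E_\tau$. The same definition applies to the quotients of $\fn$, and we put
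\[
\kappa=\inf\{k\ge1:\ \rho \text{ modulo }\fn_{k+1}\text{ is not Fuchsian}\}.
\]
Thus $\kappa=\infty$ exactly when $\rho$ is Fuchsian. We shall see that $\kappa\ge2$ exactly when the cover has no drift.

\begin{theorem}\label{main}
Let $X_\rho$ be a nilpotent cover of the torus as above.
\begin{enumerate}
\item[(i)] If $\kappa=\infty$, then for almost every $\alpha$ the flow on $X_\rho$ is recurrent and ergodic, and $|g_t(p)|\ll_\alpha(\log t)^C$ for $t\ge2$.
\item[(ii)] If $\kappa<\infty$, then for almost every $\alpha$ we have $|g_t(p)|\asymp_\alpha t^{1/\kappa}$ for $t\ge t_0(\alpha)$. In particular the flow is totally dissipative.
\end{enumerate}
Both estimates are uniform over all orbit segments which avoid $\Sigma$.
\end{theorem}

The next two theorems make the criterion explicit in two situations.

\begin{theorem}\label{sidon}
Suppose that any two of the $\binom m2$ differences $p_i-p_j$, $1\le i<j\le m$, are linearly independent over $\Z$ in the group $\T^2$. Then the flow on $X_\rho$ is recurrent in almost every direction if and only if the cover has no drift and $G$ is virtually abelian. If the cover has no drift and $G$ is not virtually abelian, then $\kappa=2$.
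\end{theorem}

\begin{theorem}\label{step}
Let $\varphi$ be a right continuous step function on $\T$ whose values generate a nilpotent group $G$.
\begin{enumerate}
\item[(a)] Either $T_{\alpha,\varphi}$ is recurrent and ergodic for almost every $\alpha$, or there is an integer $\kappa\ge1$ such that, for almost every $\alpha$, $|\varphi_n(x)|\asymp_\alpha n^{1/\kappa}$ for all $x$ and all large $n$.
\item[(b)] Let $G$ have class at most two, and let $J_1,\dots,J_m$ be the jumps of $f=\log\varphi$ at its break points $\beta_1,\dots,\beta_m$. The first alternative holds if and only if
\begin{equation}\label{crit}
\int_\T f(x)\,dx=0\qquad\text{and}\qquad \sum_{\beta_i-\beta_j=\delta}[J_i,J_j]=0\quad\text{for every }\delta\in\T .
\end{equation}
\item[(c)] For $G$ of any class, the first alternative holds if $\varphi(-x)=\varphi(x)^{-1}$ for all but finitely many $x$.
\end{enumerate}
\end{theorem}

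\begin{remark}
(1) Let $a,b$ be the standard generators of the discrete Heisenberg group, and let $\varphi$ take the values $a$, $b$, $(ab)^{-1}$ on the three thirds of the circle. There is no drift, and the product of the three values is the identity. However, the sum in \eqref{crit} equals $-9[\log a,\log b]$ for $\delta=1/3$. So for almost every $\alpha$ all orbits escape at the rate $\sqrt n$.

(2) Every value of $\kappa$ occurs. Let $G$ be torsion free of class $k\ge2$, let $\varphi$ be as in (c), and let $c\ne1$ be a $k$-fold commutator. The values of $c\varphi$ generate $G$, and $(c\varphi)_n=c^n\varphi_n$ has length $\asymp n^{1/k}$ for almost every $\alpha$.

(3) Take twelve points whose only integer relations are generated by $p_1+p_2+p_3=p_4+p_5+p_6$ and $p_7+p_8+p_9=p_{10}+p_{11}+p_{12}$. They satisfy the hypothesis of Theorem~\ref{sidon}. By Abel's theorem the two relations define a $\Z^2$-cover without drift, and this lifts to Heisenberg covers because $\Pi$ is free.

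(4) We do not treat bases of higher genus. By \cite{FU}, the alternative between ergodicity and escape is false there even for $G=\Z$.
\end{remark}

The main point of the proof is that the first nonzero drift is the boundary value of a holomorphic function of $\tau$, namely the obstruction to the Riemann--Hilbert problem. Hence it vanishes only on a null set of directions. Several earlier ideas enter. For smooth Heisenberg cocycles, Lau and Ma \cite[\S4.3 and Lemma 5.1]{LM} split the double sum, at special times, into a small error and a linear term coming from the diagonal Fourier modes. Proposition~\ref{disp} below is a splitting of this kind for step cocycles of any class at all times, and the diagonal computation is used in Section~\ref{s8}. The Riemann--Hilbert problem for unipotent monodromy was studied by Hain \cite{Ha}. Estimating long orbits along a Teichm\"uller ray is the method of Zorich \cite{Zo} and Forni \cite{Fo}. Our proof of ergodicity combines returns of this ray to a compact set, as in Masur's criterion \cite{Ma}, with an entropy argument of the type that Avez \cite{Av} used for random walks.

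\medskip
\noindent\textbf{Notation.}
We put $e(x)=\exp(2\pi ix)$, and use $\ll$, $\asymp$ and $O(\cdot)$ in the usual sense. Implied constants may depend on the cover, on $\alpha$ and on fixed auxiliary parameters, but never on $n$, $t$, $\tau$, or a point or path. The letter $C$ denotes an exponent which depends only on the Lie algebra and may change from line to line. Paths are multiplied from left to right, and $y(\gamma)=\int_\gamma dy$. We write $c_j$ for a loop which runs from the base point to a small circle about $p_j$, follows this circle counterclockwise, and returns the same way. Area is denoted by $\nu$.

\medskip
\noindent\textbf{Organization.}
Section~\ref{s2} recalls facts on nilpotent groups and boundary values. Section~\ref{s3} prepares estimates for flat metrics and abelian differentials. Sections~\ref{s4}--\ref{s6} prove Theorem~\ref{main}. Theorems~\ref{sidon} and \ref{step} are deduced in Sections~\ref{s7} and \ref{s8}, with the help of a lemma proved in Section~\ref{s9}.

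\section{Nilpotent groups and boundary values}\label{s2}

The facts in this section are classical.

\subsection{Nilpotent groups}
The torsion subgroup of a finitely generated nilpotent group $G$ is finite. The quotient by it is a lattice in a simply connected real nilpotent Lie group, the Malcev completion \cite[Chapter II]{Ra}. So $\log g\in\fn$ is defined for $g\in G$. The group $G$ has polynomial growth, and it is virtually abelian exactly when $\fn_2=0$. Choose complements $\fn_j=V_j\oplus\fn_{j+1}$, and write $\xi_j$ for the $V_j$-component of $\xi\in\fn$.

\begin{proposition}[Guivarc'h \cite{Gu}]\label{guiv}
For $g\in G$ we have $1+|g|\asymp1+\max_j|(\log g)_j|^{1/j}$.
\end{proposition}

We realize each complex nilpotent Lie algebra $\fg$ by strictly upper triangular matrices, and write $\|g\|$ for the operator norm of $g\in\exp\fg$. The maps $\exp$, $\log$ and $g\mapsto g^{-1}$ are polynomial. Since sufficiently long products of strictly upper triangular matrices vanish,
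\begin{equation}\label{prod}
\|g_1g_2\cdots g_n\|\ll\big(n\max_i\|g_i\|\big)^C .
\end{equation}

Let $\Omega$ be a $\fg$-valued Fuchsian form and $\gamma$ a path in $X$. We denote by $P_\Omega(\gamma)$ the final value of the solution of $d\Psi=\Psi\Omega$ along $\gamma$ with initial value $1$. It is multiplicative in $\gamma$ and depends only on the homotopy class of $\gamma$. Its restriction to $\Pi$ is the monodromy. It is a finite sum of iterated integrals, so
\begin{equation}\label{transp}
\|P_\Omega(\gamma)\|\ll\Big(1+\int_\gamma|\Omega|\Big)^C .
\end{equation}
If $\Omega'$ has values in the centre of $\fg$, then $P_{\Omega+\Omega'}(\gamma)=P_\Omega(\gamma)\exp\int_\gamma\Omega'$.

\subsection{Boundary values}
We need the uniqueness theorem of Luzin and Privalov, which requires no growth condition; see \cite[Chapter III]{Ko}.

\begin{proposition}\label{priv}
If a holomorphic function on $\HH$ has nontangential limit $0$ at each point of a subset of $\R$ of positive measure, then it vanishes identically.
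\end{proposition}

\section{Some preparation}\label{s3}

\subsection{Flat metrics}
For $\tau\in\HH$ and $w=(w_1,w_2)\in\R^2$ put
\[
|w|_\tau=\frac{|w_1+\tau w_2|}{\sqrt{\im\tau}} .
\]
This defines a flat metric on $\T^2$ whose area form is $dx\,dy$. Let $\mathcal W$ be the set of nonzero vectors in the cosets $p_i-p_j+\Z^2$, $0\le i,j\le m$, and put
\[
\Delta=\Delta(\tau)=2+\max_{w\in\mathcal W}|w|_\tau^{-1}.
\]
A reduced basis of $\Z^2$ consists of vectors of $\tau$-length less than $2\Delta$, so the $\tau$-diameter of $\T^2$ is less than $2\Delta$.

For a polygonal path $\gamma$ in $X$, let $\ell_\tau(\gamma)$ be its $\tau$-length plus the number of its segments. By perturbing segments which meet $\Sigma$, we find polygonal paths in $X$ with $\ell_\tau\le20\Delta$ of each of the following kinds: a path between two given points, a loop $c_j$, and a loop at $p_0$ which represents a given vector of the reduced basis.

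\begin{lemma}\label{push}
Let $0<\eps\le1/(3\Delta)$, and let $\gamma$ be a polygonal path in $X$ whose endpoints are at $\tau$-distance at least $\eps$ from $\Sigma$. Then $\gamma$ is homotopic in $X$, with fixed endpoints, to a path of $\tau$-length at most $5\ell_\tau(\gamma)$ which stays at $\tau$-distance at least $\eps$ from $\Sigma$.
\end{lemma}

\begin{proof}
The discs of radius $\eps$ about the points of $\Sigma$ are embedded and disjoint. Push $\gamma$ radially out of them. Each passage of a segment through a disc becomes an arc of length at most $\pi\eps$. Between two passages the segment covers a distance at least $\eps$. So a segment of length $l$ becomes a path of length at most $l+\pi\eps(1+l/\eps)$.
\end{proof}

In particular, for fixed $\tau$, the loops at $p_0$ with bounded $\ell_\tau$ lie in finitely many homotopy classes.

\subsection{Tame directions}
Given $\alpha\in\R$, put $\tau_n=\alpha+i4^{-n}$ for $n\ge1$, and write $|\cdot|_n$ and $\ell_n$ for $|\cdot|_{\tau_n}$ and $\ell_{\tau_n}$. Then
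\begin{equation}\label{norm}
|w|_n^2=4^n(w_1+\alpha w_2)^2+4^{-n}w_2^2 .
\end{equation}
The vectors $(1,0)$ and $(\alpha,-1)$ are orthogonal for this norm, and have lengths $2^n$ and $2^{-n}$. For $r>0$ let
\[
U_n(r)=\{\tau:\ 4^{-n-1}\le\im\tau\le4^{-n},\ |\re\tau-\alpha|\le r4^{-n}\}.
\]
This set contains $\tau_n$ and $\tau_{n+1}$, and on it $|\cdot|_\tau\asymp_r|\cdot|_n$. Near $\alpha$, each nontangential cone at $\alpha$ is contained in $\bigcup_nU_n(r)$ for some $r$.

We call an irrational number $\alpha$ {\it tame} if $\Delta(\tau_n)\ll n$ and, for some $K$, the set $\{n:\Delta(\tau_n)\le K\}$ has positive upper density.

\begin{lemma}\label{tame}
Almost every $\alpha$ is tame.
\end{lemma}

\begin{proof}
Let $I$ be a unit interval and $0<\eps\le1$. If $w\in\mathcal W$ and $|w|_n\le\eps$, then $|w_2|\le\eps2^n$ and $|w_1+\alpha w_2|\le\eps2^{-n}$. For large $n$ this excludes $w_2=0$. The nonzero values of $w_2$ lie in finitely many cosets of $\Z$, and are bounded away from $0$. So $O(\eps2^n)$ of them are in range, and each accounts for a set of $\alpha\in I$ of measure $O(\eps2^{-n})$. Hence, for large $n$,
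\[
\operatorname{meas}\{\alpha\in I:\ \Delta(\tau_n)\ge2+\eps^{-1}\}\ll\eps^2 .
\]
The Borel--Cantelli lemma with $\eps=1/n$ gives the first condition. By Fatou's lemma, the lower density of $\{n:\Delta(\tau_n)>K\}$ has integral $O(K^{-2})$ over $I$. Letting $K\to\infty$ gives the second condition.
\end{proof}

\subsection{Abelian differentials}
Fix lifts $(x_j,y_j)\in\R^2$ of the points $p_j$, and put $z_j=x_j+\tau y_j$. The Fuchsian forms on $E_\tau$ with values in a finite dimensional complex vector space $V$ are the forms
\[
\Omega=\Big(\mu+\sum_{j=1}^mA_j\,\zeta_\tau(z-z_j)\Big)dz,\qquad \mu,A_j\in V,\quad \sum_jA_j=0,
\]
where $\zeta_\tau$ is the Weierstrass zeta function. We say that $\Omega$ depends holomorphically on $\tau$ if $\mu$ and the $A_j$ do. The pull-back of such a family to a fixed path in $X$ is holomorphic in $\tau$. Hence so are its periods and its monodromy.

Let $\|\Omega\|_\tau$ be the supremum of $|\Omega(w)|$ over the tangent vectors $w$ with $|w|_\tau\le1$ which are based at $\tau$-distance at least $1/(3\Delta)$ from $\Sigma$. By Lemma~\ref{push} and \eqref{transp}, every polygonal loop $\gamma$ at $p_0$ satisfies
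\begin{equation}\label{loop}
\Big|\int_\gamma\Omega\Big|\le5\|\Omega\|_\tau\,\ell_\tau(\gamma),\qquad
\|P_\Omega(\gamma)\|\ll\big(1+\|\Omega\|_\tau\,\ell_\tau(\gamma)\big)^C,
\end{equation}
where in the second estimate $V$ is a nilpotent Lie algebra.

\begin{lemma}\label{abel}
Let $\tau\in\HH$.
\begin{enumerate}
\item[(a)] Every homomorphism $\chi:\Pi\to V$ has a unique expression $\chi(\gamma)=\int_\gamma\Omega+\lambda y(\gamma)$ with $\Omega$ a Fuchsian form on $E_\tau$ and $\lambda\in V$. If $\chi$ depends holomorphically on $\tau$, so do $\Omega$ and $\lambda$.
\item[(b)] If $\sum_jA_j=0$, there is a Fuchsian form $\Theta$ with residues $A_j$ such that $\|\Theta\|_\tau\ll\Delta^C\max_j|A_j|$.
\item[(c)] Let $\omega$ be a $1$-form with constant coefficients. If $|\int_\gamma\omega|\le R$ for all loops at $p_0$ with $\ell_\tau(\gamma)\le20\Delta$, then $|\omega(w)|\le4R\Delta|w|_\tau$ for all $w\in\R^2$.
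\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map $(\mu,(A_j),\lambda)\mapsto\chi$ is linear, and both spaces have dimension $(m+1)\dim V$. If $\chi=0$, the residues vanish, so $\mu\,dz+\lambda\,dy=0$ and $\mu=\lambda=0$. Thus the map is invertible. It is holomorphic in $\tau$, and therefore so is its inverse.

(b) Use the coordinate $u=z/\sqrt{\im\tau}$, and let $\Lambda$ be the period lattice in this coordinate. It has $O(1+R^2\Delta^2)$ points in a disc of radius $R$. Hence its zeta function
\[
\zeta(u)=\frac1u+\sum_{w\in\Lambda\setminus\{0\}}\frac{u^2}{w^2(u-w)}
\]
is $O(\Delta^C)$ when $|u|\le4\Delta$ and $\operatorname{dist}(u,\Lambda)\ge1/(3\Delta)$. Choose lifts $u_j$ of the $p_j$ with $|u_j|\le2\Delta$, and take $\Theta=\sum_jA_j\zeta(u-u_j)\,du$. Every point of the torus has a lift with $|u|\le2\Delta$, and the bound follows.

(c) The reduced basis spans a parallelogram of area $1$. So the coordinates of $w$ in this basis are at most $2\Delta|w|_\tau$ in absolute value.
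\end{proof}

\section{Initial steps for the proof of Theorem~\ref{main}}\label{s4}

In this section and in Section~\ref{s6}, $\fg$ is any complex nilpotent Lie algebra, $\fz$ is a subspace of its centre, and $\rho:\Pi\to\exp\fg$ is a homomorphism {\it whose reduction modulo $\fz$ is Fuchsian}.

\subsection{The central drift}
The following lemma is the core of the argument. We prove it in Section~\ref{s6}.

\begin{lemma}\label{key}
{\rm(a)} For each $\tau\in\HH$ there is a unique pair, consisting of a $\fg$-valued Fuchsian form $\Omega_\tau$ on $E_\tau$ and a vector $\lambda(\tau)\in\fz$, such that
\begin{equation}\label{RH}
\rho(\gamma)=P_{\Omega_\tau}(\gamma)\exp\big(\lambda(\tau)y(\gamma)\big)\qquad(\gamma\in\Pi).
\end{equation}
Both depend holomorphically on $\tau$. In particular, $\rho$ is Fuchsian if and only if $\lambda$ vanishes identically.

{\rm(b)} If $\alpha$ is tame, there is $\lambda(\alpha)\in\fz$ such that, for all $r>0$, $n\ge1$ and $\tau\in U_n(r)$,
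\[
\|\Omega_\tau\|_\tau\ll_r n^C\qquad\text{and}\qquad|\lambda(\tau)-\lambda(\alpha)|\ll_r2^{-n}n^C .
\]
\end{lemma}

By (b), $\lambda(\alpha)$ is the nontangential limit of $\lambda$ at $\alpha$. Applying Proposition~\ref{priv} to the coordinates of $\lambda$, we conclude that
\begin{equation}\label{01}
\begin{aligned}
&\lambda(\alpha)=0\text{ for every tame }\alpha&&\text{if $\rho$ is Fuchsian},\\
&\lambda(\alpha)\ne0\text{ for almost every }\alpha&&\text{if $\rho$ is not Fuchsian}.
\end{aligned}
\end{equation}

\subsection{Formula for the displacement}

\begin{proposition}\label{disp}
Let $\alpha$ be tame. Uniformly over the orbit segments which avoid $\Sigma$,
\[
\log g_t(p)=-t\lambda(\alpha)+O\big(\log^C(t+3)\big)\qquad(t\ge0).
\]
\end{proposition}

\begin{proof}
Since $\lambda(\alpha)$ is central, $\rho'(\gamma)=\rho(\gamma)\exp(-\lambda(\alpha)y(\gamma))$ is a homomorphism. By \eqref{norm} we have $|y(\gamma)|\le2^j\ell_j(\gamma)$. So Lemma~\ref{key} at $\tau=\tau_j$ and \eqref{loop} give
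\begin{equation}\label{twist}
\|\rho'(\gamma)\|\ll\big(j\,\ell_j(\gamma)\big)^C
\end{equation}
for every $j\ge1$ and every polygonal loop $\gamma$ at $p_0$.

For $p\in X$ choose paths $\sigma_{j,p}$ from $p_0$ to $p$ with $\ell_j(\sigma_{j,p})\ll j$ and $\sigma_{1,p}=\sigma_p$. Let $\gamma$ be the orbit segment from $p$ to $q=S_tp$, and let $n\ge1$ be minimal with $t\le2^n$. Then $\ell_n(\gamma)\le2$. The loop $\sigma_p\gamma\sigma_q^{-1}$ is homotopic to
\[
(\sigma_{1,p}\sigma_{2,p}^{-1})\cdots(\sigma_{n-1,p}\sigma_{n,p}^{-1})\,
(\sigma_{n,p}\gamma\sigma_{n,q}^{-1})\,
(\sigma_{n,q}\sigma_{n-1,q}^{-1})\cdots(\sigma_{2,q}\sigma_{1,q}^{-1}).
\]
Each of these $2n-1$ loops has $\ell_j\ll j$ for some $j\le n$. By \eqref{twist} and \eqref{prod}, $\|\rho'(\sigma_p\gamma\sigma_q^{-1})\|\ll n^C$. Since $y(\sigma_p\gamma\sigma_q^{-1})=-t+O(1)$, it remains to take logarithms.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s5}

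We return to the cover $X_\rho$ with deck group $G$. Proposition~\ref{disp} and \eqref{01}, applied with $\fg=\fz=\fn/\fn_2$, show that the cover has no drift exactly when $\kappa\ge2$.

\subsection{Case of finite $\kappa$}
Apply Section~\ref{s4} with $\fg=\fn/\fn_{\kappa+1}$ and $\fz=\fn_\kappa/\fn_{\kappa+1}$. For almost every $\alpha$ we obtain
\begin{equation}\label{lin}
\log g_t(p)\equiv-t\lambda(\alpha)+O\big(\log^C(t+3)\big)\pmod{\fn_{\kappa+1}},\qquad 0\ne\lambda(\alpha)\in\fn_\kappa/\fn_{\kappa+1}.
\end{equation}
Proposition~\ref{guiv} now gives $|g_t(p)|\gg t^{1/\kappa}$ for large $t$.

For the upper bound we use a doubling argument, as in Lyons' extension theorem \cite{Ly}. Let $M_j(t)$ be the supremum of $|(\log g_s(p))_j|$ over all $0\le s\le t$ and all admissible $p$. It is finite by the remark after Lemma~\ref{push}. We claim that $M_j(t)\ll t^{j/\kappa}$ for $t\ge1$. For $j\le\kappa$ this follows from \eqref{lin}.

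Let $j>\kappa$, and assume the claim for smaller indices. We have $g_{2s}(p)=g_s(p)g_s(S_sp)$. In the Baker--Campbell--Hausdorff formula, the $V_j$-component of the bracket terms is a polynomial in the components of index $i<j$. Its degree is at most $j$ when $V_i$ is given weight $i$. Hence
\[
M_j(2t)\le2M_j(t)+O(t^{j/\kappa}).
\]
Since $j/\kappa>1$, iteration proves the claim for $j$. By Proposition~\ref{guiv}, $|g_t(p)|\ll t^{1/\kappa}$.

Let $D\subset X_\rho$ be the set of endpoints of the lifts of the paths $\sigma_p$ from a fixed lift of $p_0$. It is a fundamental domain for $G$, and $S_t$ carries the point of $D$ over $p$ into $g_t(p)D$. Thus every orbit spends a bounded time in each translate of $D$, and (ii) is proved.

\subsection{Case of infinite $\kappa$}
Fix a tame $\alpha$. Proposition~\ref{disp} with $\fg=\fn$ and $\fz=0$, together with Proposition~\ref{guiv}, gives $|g_t(p)|\ll\log^C(t+3)$. As $G$ has polynomial growth,
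\begin{equation}\label{range}
\nu\Big(\bigcup_{0\le t\le T}S_tD\Big)\ll\log^C(T+3).
\end{equation}
It remains to prove ergodicity. Recurrence then follows, because each orbit has area zero.

Let $K$ be as in the definition of tameness, and call $n$ {\it thick} if $\Delta(\tau_n)\le K$. Let $G_0$ be the normal closure of $\rho(c_1),\dots,\rho(c_m)$ in $G$.

\begin{lemma}\label{span}
If $\kappa\ge2$, then $G/G_0$ is finite, and the vectors $\log\rho(c_j)$ span $\fn/\fn_2$.
\end{lemma}

\begin{proof}
Let $\chi:G\to\R$ be a homomorphism which vanishes on $G_0$. It is induced by a linear form on $\fn/\fn_2$, so $\chi\circ\rho$ is the period map of a scalar Fuchsian form on $E_\tau$. This form has no residues, and hence equals $\mu\,dz$. Its periods $\mu$ and $\mu\tau$ are real, so $\mu=0$ and $\chi=0$. This proves the second assertion. It also proves the first, since $G/G_0$ is a quotient of $\Z^2$.
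\end{proof}

Thus $X_\rho/G_0$ is a finite unbranched cover of $\T^2$ with finitely many points removed, and the flow on it is ergodic. The group $G$ acts on the flow invariant subsets of $X_\rho$, taken modulo null sets. Let $E$ be the kernel of this action. It suffices to show that $G_0\subset E$.

Suppose not, and put $Y=X_\rho/E$. Then $G/E$ acts faithfully on the invariant subsets of $Y$, and the image $H$ of $G_0$ in $G/E$ is nontrivial.

\subsubsection{A deck transformation carried by short loops}
The surface $X'=Y/H$ is a finite unbranched cover of the torus with finitely many punctures. The loops about each puncture of $X'$ define a conjugacy class of $H$, and these classes generate $H$. Let $s\ge1$ be the class of $H$. The $s$-fold commutator $[h_1,\dots,h_s]$ is central in $H$, is multiplicative in each variable, and depends only on the images of the $h_i$ in $H/[H,H]$. So there are punctures $q_1,\dots,q_s$ of $X'$, not necessarily distinct, and a central element $c\ne1$ of $H$ such that
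\[
[h_1,\dots,h_s]=c\quad\text{whenever each $h_i$ lies in the conjugacy class of $q_i$}.
\]

By faithfulness, there is an invariant set $A'$ with $cA'\ne A'$. Replacing $A'$ by its complement if necessary, we may assume that $A=A'\setminus cA'$ has positive area. Then
\begin{equation}\label{disj}
\nu(A\cap c^{-1}A)=0 .
\end{equation}
We may take $A$ to be a union of complete orbits. Let $B$ be the intersection of $A$ with the image in $Y$ of a translate of $D$, chosen so that $\nu(B)>0$. Then $B$ projects injectively to $X$. Fix $0<\eps\le1/(3K)$ with $m\pi\eps^2<\nu(B)/2$. Let $B^*_n$ be the set of points of $B$ whose projection is at $\tau_n$-distance at least $\eps$ from $\Sigma$. Then $\nu(B_n^*)\ge\nu(B)/2$.

Let $n$ be thick and $p\in B_n^*$. The $\tau_n$-diameter of $X'$ is bounded independently of $n$. So there are loops about $q_1,\dots,q_s$, based at the image of $p$ in $X'$, with bounded $\ell_n$. Form their $s$-fold commutator, and apply Lemma~\ref{push} to its projection to $X$. Lifting to $Y$, we get a path from $p$ to $cp$ which stays at $\tau_n$-distance at least $\eps$ from the punctures. Its $\tau_n$-length is at most a constant $L$, independent of $n$ and $p$. Its projection is null-homotopic in $\T^2$, so it develops into a {\it closed} plane curve $\Gamma$.

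Use coordinates in the plane which are orthonormal for $|\cdot|_n$, with origin at the initial point of $\Gamma$, first axis along $(1,0)$ and second axis along $(\alpha,-1)$. Put
\[
\eta=\eps/5,\qquad Q=4\lceil L/\eta\rceil,\qquad T_n=2^n\eta/Q .
\]
Cut $\Gamma$ into $\lceil L/\eta\rceil$ arcs of length at most $\eta$, round their endpoints to the nearest points of $\eta\Z^2$, and join consecutive points by monotone lattice paths. This gives a closed lattice path, with at most $Q$ steps of length $\eta$, which follows $\Gamma$ at distance at most $3\eta$.

Let $h_s$ be the flow on $Y$ with velocity $(1,0)$. We allow four kinds of {\it moves}:
\[
q\mapsto h_{\pm\eta2^{-n}}\,q,\qquad\qquad q\mapsto S_tq\quad\text{with }|t\mp QT_n|<T_n .
\]
The first two are exact lattice steps along the first axis. The last two are lattice steps along the second axis, with an error less than $\eta/Q$ along that axis. Perform, starting at $p$, any sequence of moves of the kinds prescribed by the lattice path. The resulting path follows $\Gamma$ at distance at most $4\eta<\eps$, so the straight line homotopy between the two avoids the punctures. Its development ends on the second axis. Therefore
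\begin{equation}\label{land}
\text{every such sequence of moves ends on the orbit of $cp$.}
\end{equation}

\subsubsection{An entropy estimate}
We shall show that the moves can be made without leaving $B$. For $W\subset B$ and $T>0$ put
\[
f^W_T(q)=\frac1T\int_0^T\mathbf 1_W(S_{-t}q)\,dt .
\]
Then $0\le f_T^W\le f_T^B\le1$ and $\int f^W_T\,d\nu=\nu(W)$. Let $\psi(u)=-u\log u$ and $\mathcal H(T)=\int\psi(f_T^B)\,d\nu$. By Jensen's inequality and \eqref{range},
\[
0\le\mathcal H(T)\le\nu(B)\log\frac{\nu\{f^B_T>0\}}{\nu(B)}\ll\log\log(T+3).
\]
Since $\psi''(u)=-1/u$, for $u,v\ge0$ not both zero we have
\[
\psi\Big(\frac{u+v}2\Big)-\frac{\psi(u)+\psi(v)}2\ge\frac{(u-v)^2}{8(u+v)} .
\]
Now $f^B_{2T}=\frac12(f^B_T+f^B_T\circ S_{-T})$, so the Cauchy--Schwarz inequality gives
\[
\|f_T^B-f_T^B\circ S_T\|_1^2\le16\,\nu(B)\big(\mathcal H(2T)-\mathcal H(T)\big).
\]
Let $\delta_n$ be the value of the norm on the left at $T=T_n$. Summing, we get $\sum_{n\le N}\delta_n^2\ll\log N$ for $N\ge2$. The thick integers have positive upper density, so $\delta_n\to0$ along some infinite sequence of thick $n$.

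\subsubsection{Completion of the proof}
Fix $n$ and write $T=T_n$. Put $B_0=B$. Let $B_{i+1}$ be the set of $p\in B$ such that $h_{\pm\eta2^{-n}}p\in B_i$ for both signs and, for each sign, $S_tp\in B_i$ for a set of $t$ of positive measure in the interval $|t\mp QT|<T$.

Let $W$ be the set of $p\in B$ which fail the last condition for the upper sign. If $f^W_T(q)>0$, then $q=S_up$ with $p\in W$ and $0<u<T$, and so $f_T^{B_i}(S_{QT}q)=0$. It follows that $f^W_T\le|f^B_T-f^{B_i}_T\circ S_{QT}|$. Hence
\[
\nu(W)\le\|f^B_T-f^{B_i}_T\circ S_{QT}\|_1\le Q\delta_n+\nu(B\setminus B_i).
\]
The lower sign is treated in the same way. Adding the contributions of the two horizontal moves, we obtain
\[
\nu(B\setminus B_{i+1})\le4\,\nu(B\setminus B_i)+2Q\delta_n+2\,\nu(B\,\triangle\,h_{\eta2^{-n}}B).
\]
The last term tends to $0$ as $n\to\infty$, because $h_s$ acts continuously on $L^1(\nu)$. Since $Q$ is fixed, there is a thick $n$ with $\nu(B\setminus B_Q)<\nu(B)/2$. For this $n$, the set $B_Q\cap B_n^*$ has positive area.

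Let $p\in B_Q\cap B_n^*$. We can perform the prescribed moves so as to land successively in $B_{Q-1},B_{Q-2},\dots$. The final point lies in $B\subset A$, and by \eqref{land} it lies on the orbit of $cp$. Hence $cp\in A$, which contradicts \eqref{disj}. This completes the proof of Theorem~\ref{main}, subject to Lemma~\ref{key}.

\section{Proof of Lemma~\ref{key}}\label{s6}

We argue by induction on $\dim\fg$, the case $\fg=0$ being trivial. We may assume that $\fz\ne0$. Indeed, if $\fz=0$ then $\rho$ is Fuchsian, and the lemma for the whole centre of $\fg$ gives the result, with $\lambda=0$ by uniqueness.

Apply the induction hypothesis to $\fg/\fz$ and its zero subspace. For each $\tau$ there is a unique Fuchsian form $\bar\Omega_\tau$ whose monodromy is $\rho$ modulo $\fz$. It is holomorphic in $\tau$ and satisfies the bound in (b). Lift it to a $\fg$-valued form $\Omega^0_\tau$ by a fixed linear section of $\fg\to\fg/\fz$.

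\subsection{Existence and uniqueness}
The homomorphisms $\rho$ and $P_{\Omega^0_\tau}$ agree modulo the central subgroup $\exp\fz$. So
\begin{equation}\label{chi}
\rho(\gamma)=P_{\Omega_\tau^0}(\gamma)\exp\chi_\tau(\gamma),
\end{equation}
where $\chi_\tau:\Pi\to\fz$ is a homomorphism which depends holomorphically on $\tau$. Any form which satisfies \eqref{RH} reduces to $\bar\Omega_\tau$, and thus equals $\Omega^0_\tau+\Omega^1_\tau$ with $\Omega^1_\tau$ a $\fz$-valued Fuchsian form. For such a form, \eqref{RH} is equivalent to
\[
\chi_\tau(\gamma)=\int_\gamma\Omega^1_\tau+\lambda(\tau)y(\gamma).
\]
Hence (a) follows from Lemma~\ref{abel}(a).

\subsection{Evaluation of the residues}
Let $\alpha$ be tame, fix $r$, and let $\tau,\tau'\in U_n=U_n(r)$. Then $\Delta(\tau),\Delta(\tau')\ll n$. By \eqref{chi},
\[
\exp\big(\chi_\tau(\gamma)-\chi_{\tau'}(\gamma)\big)=P_{\Omega^0_\tau}(\gamma)^{-1}P_{\Omega^0_{\tau'}}(\gamma).
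\]
The right side involves only forms which are controlled by the induction hypothesis. So \eqref{loop} gives
\begin{equation}\label{diff}
|\chi_\tau(\gamma)-\chi_{\tau'}(\gamma)|\ll\big(n\,\ell_n(\gamma)\big)^C
\end{equation}
for every polygonal loop $\gamma$ at $p_0$.

The value $\chi_\tau(c_j)$ is $2\pi i$ times the residue of $\Omega^1_\tau$ at $p_j$. It does not depend on the path which joins $p_0$ to the small circle. For each $n$ we may therefore choose $c_j$ with $\ell_n(c_j)\ll n$, and \eqref{diff} gives $|\chi_\tau(c_j)-\chi_{\tau'}(c_j)|\ll n^C$. Summing along the chain $\tau_1,\tau_2,\dots,\tau_n,\tau$, we get $|\chi_\tau(c_j)|\ll n^C$ for $\tau\in U_n$.

For each $\tau$, let $\Theta_\tau$ be a form given by Lemma~\ref{abel}(b) with the same residues as $\Omega^1_\tau$. Then, for some $\mu_\tau\in\fz$,
\begin{equation}\label{split}
\Omega^1_\tau=\Theta_\tau+\mu_\tau(dx+\tau\,dy),\qquad \|\Theta_\tau\|_\tau\ll n^C\quad(\tau\in U_n).
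\end{equation}

\subsection{Evaluation of $\mu_\tau$ and $\lambda(\tau)$}
Consider the form with constant coefficients
\[
\omega=\mu_\tau(dx+\tau\,dy)-\mu_{\tau'}(dx+\tau'dy)+\big(\lambda(\tau)-\lambda(\tau')\big)dy .
\]
Its period over $\gamma$ is $\chi_\tau(\gamma)-\chi_{\tau'}(\gamma)-\int_\gamma\Theta_\tau+\int_\gamma\Theta_{\tau'}$. By \eqref{diff}, \eqref{split}, \eqref{loop} and Lemma~\ref{abel}(c),
\begin{equation}\label{om}
|\omega(w)|\ll n^C|w|_n\qquad(w\in\R^2).
\end{equation}

First take $w=(1,0)$. This gives $|\mu_\tau-\mu_{\tau'}|\ll2^nn^C$. Summing along the same chain as before, we get $|\mu_\tau|\ll2^nn^C$ for $\tau\in U_n$. Consequently
\[
\|\mu_\tau(dx+\tau\,dy)\|_\tau=|\mu_\tau|\sqrt{\im\tau}\ll n^C .
\]
With \eqref{split} and the induction hypothesis, this proves $\|\Omega_\tau\|_\tau\ll n^C$.

Next take $w=(\alpha,-1)$ in \eqref{om}. This gives
\[
\big|\mu_\tau(\alpha-\tau)-\mu_{\tau'}(\alpha-\tau')-\lambda(\tau)+\lambda(\tau')\big|\ll2^{-n}n^C .
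\]
Since $|\alpha-\tau|,|\alpha-\tau'|\ll4^{-n}$, we obtain $|\lambda(\tau)-\lambda(\tau')|\ll2^{-n}n^C$ for $\tau,\tau'\in U_n$. So $\lambda(\tau_n)$ converges to a limit $\lambda(\alpha)$, and summing the tail gives the second estimate in (b). The lemma is proved.

\section{Proof of Theorem~\ref{sidon}}\label{s7}

If the cover has drift, then $\kappa=1$. If it has no drift and $G$ is virtually abelian, then $\fn_2=0$ and $\kappa=\infty$. In view of Theorem~\ref{main}, it remains to show that $\kappa\ge3$ implies $\fn_2=0$.

Assume $\kappa\ge3$. Let $L_j\in\fn/\fn_2$ be the class of $\log\rho(c_j)$, so that $[L_i,L_j]\in\fn_2/\fn_3$. We claim that all these brackets vanish. For $m\le2$ this is clear, since $\sum_jL_j=0$.

Let $m\ge3$ and put $\delta_{ij}=p_i-p_j$. By Lemma~\ref{tech} in the final section, every primitive $v\in\Z^2$ satisfies
\begin{equation}\label{rel}
\sum_{i<j}[L_i,L_j]\sum_{u\ne0}\frac{e(u\,v\cdot\delta_{ij})}{u^3}=0 .
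\end{equation}
For $\delta\in\T^2$, M\"obius inversion gives
\[
\frac1{R^2}\sum_{\substack{v\in[1,R]^2\\ v\text{ primitive}}}e(v\cdot\delta)
=\sum_{d\ge1}\mu(d)\,\frac1{R^2}\sum_{v\in[1,R/d]^2}e(d\,v\cdot\delta),
\]
where $v$ runs over integer vectors and $\mu$ is now the M\"obius function. The term with index $d$ is at most $d^{-2}$ in modulus. So, as $R\to\infty$, the left side tends to $6/\pi^2$ if $\delta=0$, and to $0$ if $\delta$ has infinite order.

Fix $a<b$. By hypothesis, $u\delta_{ij}-\delta_{ab}$ has infinite order unless $(i,j)=(a,b)$ and $u=1$. Multiplying \eqref{rel} by $e(-v\cdot\delta_{ab})$ and averaging over primitive $v$, we get $[L_a,L_b]=0$. This proves the claim.

By Lemma~\ref{span}, the $L_j$ span $\fn/\fn_2$. Hence $\fn_2=\fn_3$, and $\fn_2=0$ because $\fn$ is nilpotent.

\section{Proof of Theorem~\ref{step}}\label{s8}

\subsection{Part (a)}
Let $\Sigma$ consist of the points $p_j=(\beta_j,0)$, with one arbitrary break point if $\varphi$ is constant, and let $p_0=(0,\frac12)$. For a loop transverse to the circle $y=0$, multiply in order the factors $\varphi(x)$ for each downward crossing at $(x,0)$ and $\varphi(x)^{-1}$ for each upward crossing. This defines a homomorphism $\rho$ of $\Pi$ onto $G$. The flow on $X_\rho$ is the suspension of $T_{\alpha,\varphi}$ with constant roof $1$.

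If the orbit of $x$ avoids the break points and $p=(x-\alpha/2,\frac12)$, then $\varphi_n(x)$ differs from $g_n(p)$ by left and right factors from a fixed finite set. By right continuity, $\varphi_n$ takes no other values at the remaining points $x$. So (a) follows from Theorem~\ref{main}, and the first alternative is the case $\kappa=\infty$. Since the drift is central in the relevant quotient, Proposition~\ref{disp} and \eqref{lin} also hold with $\varphi_n(x)$ in place of $g_n(p)$.

\subsection{Part (b)}
For $u\ne0$ we have $\widehat f(u)=(2\pi iu)^{-1}\sum_jJ_je(-u\beta_j)$, and therefore
\begin{equation}\label{diag}
[\widehat f(u),\widehat f(-u)]=\frac1{4\pi^2u^2}\sum_{i,j}[J_i,J_j]\,e\big(u(\beta_j-\beta_i)\big).
\end{equation}
The double sum vanishes for $u=0$ by antisymmetry. Distinct characters of $\Z$ are linearly independent, so the second condition in \eqref{crit} holds exactly when \eqref{diag} vanishes for all $u\ne0$.

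When \eqref{double} is integrated over $x$, only the diagonal Fourier modes survive, as in \cite[\S4.3]{LM}:
\begin{equation}\label{mean}
\int_\T\log\varphi_n(x)\,dx=n\int_\T f(x)\,dx+\frac12\sum_{u\ne0}[\widehat f(u),\widehat f(-u)]\sum_{0\le r<s<n}e\big(u(r-s)\alpha\big).
\end{equation}
If \eqref{crit} holds, this is zero for all $n$ and $\alpha$. That is incompatible with \eqref{lin}, so $\kappa=\infty$.

Conversely, let $\kappa=\infty$. Here $\log\rho(c_j)\equiv-J_j$ modulo $\fn_2$. Lemma~\ref{tech} with $v=(u,1)$ gives
\[
\sum_{i,j}[J_i,J_j]\,b\big(u(\beta_i-\beta_j)\big)=0\qquad(u\in\Z),
\]
where $b(x)=\sum_{l\ge1}l^{-3}\sin2\pi lx$. By M\"obius inversion, $\sum_{d\ge1}\mu(d)d^{-3}b(dx)=\sin2\pi x$. So the same relations hold with $\sin2\pi x$ in place of $b(x)$. They hold with $\cos2\pi x$ by antisymmetry. Thus \eqref{diag} vanishes for all $u\ne0$, and \eqref{mean} equals $n\int f$. For tame $\alpha$ it is $O(\log^Cn)$ by Proposition~\ref{disp}. Hence $\int f=0$.

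\subsection{Part (c)}
For all but countably many $\alpha$, the odd multiples of $\alpha/2$ avoid the finite exceptional set. For such $\alpha$ and $x=-(2n-1)\alpha/2$,
\[
\varphi_{2n}(x)=\varphi\big(-\tfrac{2n-1}2\alpha\big)\cdots\varphi\big(-\tfrac12\alpha\big)\,\varphi\big(\tfrac12\alpha\big)\cdots\varphi\big(\tfrac{2n-1}2\alpha\big)=1 .
\]
This excludes the second alternative in (a).

\section{A technical lemma}\label{s9}

\begin{lemma}\label{tech}
Suppose that $\kappa\ge3$. Let $L_j$ be the class of $\log\rho(c_j)$ in $\fn/\fn_2$, and let $b(x)=\sum_{u\ge1}u^{-3}\sin2\pi ux$. Then, for every primitive $v\in\Z^2$,
\[
\sum_{i,j=1}^m[L_i,L_j]\,b\big(v\cdot(p_i-p_j)\big)=0\qquad\text{in }\fn_2/\fn_3 .
\]
\end{lemma}

\begin{proof}
We work in $\fn/\fn_3=V_1\oplus V_2$, where $\rho$ is Fuchsian. A change of coordinates in $\mathrm{SL}_2(\Z)$ permutes the complex structures $E_\tau$. A change of base point conjugates the monodromy, and this can be undone by conjugating $\Omega$. After a translation we may thus assume that $v=(0,1)$, $p_0=(0,0)$ and $0<x_j,y_j<1$ for $1\le j\le m$.

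Let $\tau=iR$ with $R\to\infty$, and let $\Omega=\Phi(z)\,dz$ be the Fuchsian form with monodromy $\rho$ and residues $A_j$. Subscripts $1$ and $2$ on $\Omega$, $\Phi$ and the function $a$ below denote components in $V_1$ and $V_2$. In a Lie algebra of class two,
\begin{equation}\label{magnus}
\begin{aligned}
\log P_\Omega(\gamma)&=\int_\gamma\Omega+\frac12\int_\gamma\Big[\int\Omega_1,\ \Omega_1\Big],\\
\log P_\Omega(\sigma\gamma\sigma^{-1})&=\log P_\Omega(\gamma)+\Big[\int_\sigma\Omega_1,\int_\gamma\Omega_1\Big].
\end{aligned}
\end{equation}
In the first line, the inner integral runs from the start of $\gamma$ to the current point.

Since $\sum_jA_j=0$, the function $\Phi$ differs by a constant from
\[
\pi\sum_{l\in\Z}\sum_jA_j\cot\pi(z-z_j+l\tau).
\]
At a fixed distance from $\Z$ we have $\cot\pi w=-i\operatorname{sgn}(\im w)+O(e^{-2\pi|\im w|})$. Hence, at a fixed distance from the poles in the $z$-plane,
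\begin{equation}\label{cusp}
\Phi(x+\tau y)=a(y)+O\Big(\sum_{j}|A_j|\sum_{l\in\Z}e^{-2\pi R|y-y_j+l|}\Big),
\end{equation}
and the same holds for each component separately. Here $a$ is a step function of period $1$, to which $p_j$ contributes a jump $-2\pi iA_j$ at $y_j$. For $y\notin\{y_1,\dots,y_m\}+\Z$, $a(y)$ is the period of $\Omega$ over the horizontal circle at height $y$.

The periods of $\Omega_1$ are determined by $\rho$. So $a_1$ does not depend on $R$, and its jumps are $-L_j$. By \eqref{cusp}, $\Phi_1=O(1)$ at a fixed distance from the poles. Let $\gamma_y$ be the vertical segment from $(0,0)$ to $(0,y)$, and put $F(y)=\int_0^ya_1$. Then, uniformly for $0\le y\le1$,
\begin{equation}\label{first}
\int_0^1|\Phi_1(\tau s)-a_1(s)|\,ds\ll\frac1R,\qquad \int_{\gamma_y}\Omega_1=\tau F(y)+O(1).
\end{equation}
The period over the loop $\gamma_1$ does not depend on $R$, so $F(1)=0$.

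Next we bound the residues. Fix a small $\eps>0$. Represent $c_j$ by a fixed path $\sigma$ from $p_0$ to $p_j+(\eps,0)$, followed by the circle $|z-z_j|=\eps$ and by $\sigma^{-1}$. The homotopy class of this loop does not depend on $R\ge1$. On the circle $\int|\Omega_1|\ll1$, while $\int_\sigma\Omega_1=O(R)$. So \eqref{magnus} gives $\log\rho(c_j)=2\pi iA_j+O(R)$, and thus $A_j=O(R)$.

Now apply \eqref{magnus} to the horizontal circle at a fixed height $y\ne y_1,\dots,y_m$, conjugated by $\gamma_y$. Its monodromy does not depend on $R$, so
\begin{equation}\label{second}
a_2(y)=-\tau[F(y),a_1(y)]+O(1).
\end{equation}
Both $a_2$ and $[F,a_1]$ are constant between consecutive $y_j$. Hence \eqref{second} is uniform in $y$.

Finally consider the loop $\gamma_1$, and put $I=\int_0^1[F(y),a_1(y)]\,dy$. By \eqref{cusp}, \eqref{second} and the bound $A_j=O(R)$,
\[
\int_{\gamma_1}\Omega_2=\tau\int_0^1a_2(y)\,dy+O(R)=-\tau^2I+O(R).
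\]
By \eqref{first}, the bracket term in the first line of \eqref{magnus} is $\frac12\tau^2I+O(R)$. Therefore
\[
(\log\rho(\gamma_1))_2=-\tfrac12\tau^2I+O(R).
\]
The left side does not depend on $R$, so $I=0$.

It remains to compute $I$. We have $\widehat{a_1}(0)=F(1)=0$ and, for $u\ne0$,
\[
\widehat{a_1}(u)=-\frac1{2\pi iu}\sum_jL_je(-uy_j),\qquad \widehat F(u)=\frac{\widehat{a_1}(u)}{2\pi iu}.
\]
Parseval's identity gives
\[
I=\sum_{u\ne0}[\widehat F(u),\widehat{a_1}(-u)]=-\frac1{4\pi^3}\sum_{i,j}[L_i,L_j]\,b(y_i-y_j),
\]
and the lemma follows.
\end{proof}

\end{document}
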